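\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\def\R{\mathbb{R}}
\def\ep{\varepsilon}
\def\ls{\lesssim}
\def\la{\lessapprox}
\def\p{\partial}
\def\dt{\partial_t}
\def\nab{\nabla}
\def\sg{\mathbb{D}}
\def\T{\mathbb{T}}
\def\N{\mathcal{N}}
\def\cL{\mathcal{L}}
\def\I{\mathcal{I}}
\def\M{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\def\bU{\mathbf{U}}
\def\bO{\mathbf{O}}
\def\bI{\mathbf{I}}
\def\bM{\mathbf{M}}
\def\sC{\mathsf{C}}
\def\sv{\mathsf{v}}
\def\spp{\mathsf{p}}
\def\sh{\mathsf{h}}
\def\aff{\mathrm{aff}}

\title[Viscous surface waves over a curved bottom]{Failure of small-data global existence for viscous surface waves without surface tension over a curved bottom}
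\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a horizontally infinite, three-dimensional layer of viscous incompressible fluid under gravity, with a free upper surface and no surface tension. Over a flat bottom, small smooth disturbances of the state of rest are known to give global solutions. The same question over a curved bottom was left open by Guo--Tice and by Wang. We show that in general the answer is negative. There is a smooth bottom, of bounded depth and arbitrarily small slope, over which compatible data that are arbitrarily small in any prescribed Sobolev norm admit no global regular solution with a graph as its surface: a solution that survives until a certain finite time has overturned by then. The bottom converts a very long wave into a weak but persistent converging flow on the surface, and this flow steepens a very short wave faster than gravity can flatten it.
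\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation in Eulerian coordinates}
Let $b:\R^2\to(0,\infty)$ be a given depth function, and let a fluid fill the region
\[
\Omega(t)=\{y=(y_h,y_3)\in\R^3 \mid -b(y_h)<y_3<\eta(y_h,t)\}
\]
between the bottom $\Sigma_b$ and the free surface $\Sigma(t)$. We normalize density, viscosity and gravity to one and remove the hydrostatic part of the pressure. The velocity $u$, the pressure $p$ and the height $\eta$ then solve
\begin{equation}\label{ns}
\begin{cases}
\dt u+u\cdot\nab u-\dv\T(u,p)=0,\quad \dv u=0&\text{in }\Omega(t),\\
\T(u,p)n+y_3n=0,\quad \dt\eta=u_3-u_h\cdot D\eta&\text{on }\Sigma(t),\\
u=0&\text{on }\Sigma_b.
\end{cases}
\end{equation}
Here $\T(u,p)=\sg u-pI$, $\sg u=\nab u+(\nab u)^T$, $D$ is the horizontal gradient and $n$ is the outer unit normal. The data are $\eta_0$ and $u_0:\Omega(0)\to\R^3$.

\subsection{Reformulation in a fixed domain}
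We need coordinates that allow the surface to overhang. Put $\Omega=\{-b<x_3<0\}$ and $\Sigma=\{x_3=0\}$. A \emph{state} is a time-dependent triple $\bU=(\Phi,u,p)$ on $\Omega$ with $\Phi=x$ and $u=0$ on $\Sigma_b$. With $(\nab f)_{ij}=\p_jf_i$, set
\[
F=\nab\Phi,\quad J=\det F,\quad \sC=JF^{-T},\quad \nab_\Phi u=\nab u\,F^{-1},\quad \mathsf S=(\nab_\Phi u+(\nab_\Phi u)^T-pI)\sC .
\]
Define $\N=(\N_1,\dots,\N_4)$ by
\begin{equation}\label{Ndef}
\begin{aligned}
\N_1&=J\big(\dt u+\nab_\Phi u\,(u-\dt\Phi)\big)-\dv\mathsf S,&\N_2&=\sC:\nab u&&\text{in }\Omega,\\
\N_3&=\mathsf Se_3+\Phi_3\sC e_3,&\N_4&=(\dt\Phi-u)\cdot\sC e_3&&\text{on }\Sigma.
\end{aligned}
\end{equation}
Then $\N(\bU)=0$ is the free boundary problem in $\Phi(\Omega,t)$, and it is \eqref{ns} when $\Phi(\Sigma,t)$ is a graph. We will often use the Piola identity $\dv\sC=0$.

A \emph{regular solution} on $[0,T]$ is a state with $\N(\bU)=0$ such that the maps $\Phi(\cdot,t)$ are uniformly bi-Lipschitz and $(\Phi-x,u,p)\in C^2([0,T];H^5(\Omega))$. The solutions of \cite{GTinf,W} are regular in this sense. We call the data \emph{compatible to order $K$} if some state attains them and satisfies $\dt^j\N(\bU)|_{t=0}=0$ for $0\le j\le K$. For large $K$ this contains the compatibility conditions of \cite{GTlwp}.

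\subsection{Previous results}
Beale \cite{B1} solved \eqref{ns} locally in time and found an obstruction to the most direct global theory. With surface tension, he proved that small data give global solutions, also over a curved bottom \cite{B2}. Without surface tension, large-time existence was studied by Sylvester \cite{Sy} and by Tani and Tanaka \cite{TT}; see \cite{GTinf,W} for a discussion of these works and of the role of decay. Later local theories are in \cite{GTlwp,Wu}.

In the horizontally periodic case the rest state is stable. This is due to Hataya \cite{Ha} for a flat bottom and to Guo and Tice \cite{GTper} for a curved one. In the infinite layer, Guo and Tice \cite{GTinf} proved global existence and decay over a \emph{flat} bottom under a low-frequency condition on the data, and Gui \cite{Gui} gave a Lagrangian proof. Wang \cite{W} removed the low-frequency condition and also treated two dimensions. He singled out the infinite layer over a curved bottom as an open problem.

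Breakdown is known from data that are far from equilibrium, in the form of splash singularities \cite{CCFGG,CS2}. We show here that over a suitable curved bottom, breakdown occurs from data arbitrarily close to rest.

\section{Main results}

\subsection{Statement of the results}

\begin{thm}\label{main}
There is a bounded smooth function $b\ge1$ on $\R^2$, with $|D^kb|\le C_k(1+|x_h|)^{-k}$ for all $k$ and with $\sup|Db|$ as small as desired, for which the following holds. For every integer $K\ge5$ and every $\delta>0$ there are a time $T<\infty$ and data $(u_0,\eta_0)$, compatible to order $K$, such that
\[
\|u_0\|_{H^K(\Omega(0))}+\|\eta_0\|_{H^K(\R^2)}\le\delta
\]
and such that regular solutions with these data have two properties.
\begin{enumerate}
\item On any interval $[0,T']\subset[0,T]$ of existence, the surface stays in $\{|y_3|\le\delta\}$, and the integral $\int_0^{T'}\|\nab u\|_{L^\infty}dt$ of the Eulerian velocity gradient is bounded independently of $T'$.
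\item If the solution exists on $[0,T]$, then $n_3<-1/10$ at some point of its surface at time $T$.
\end{enumerate}
In particular, \eqref{ns} has no regular solution on $[0,T]$ with these data.
\end{thm}

\begin{remark}
Thus the global existence theorem of \cite{W} becomes false in three dimensions if the constant depth is replaced by $b$, however many derivatives of the data are assumed small. The proof uses no local existence theory, and none is proved here.
\end{remark}

\begin{remark}
Far from the origin, $b$ is a nonconstant function of the polar angle. We make no claim about asymptotically flat bottoms, about two dimensions, or about data that are also small in a negative Sobolev norm.
\end{remark}

\subsection{Strategy of the proof}
To leading order, long waves obey $\dt\eta=\frac13\dv(b^3D\eta)$ and short waves obey $\dt\eta=-\frac12|D|^{-1}\eta$. So gravity hardly acts on short waves, and they can be steepened by any strain along the surface. Over a flat bottom the strain created by a long wave is of size $D^2\eta$, and the decay of this quantity is the basis of \cite{W}. Over a curved bottom it can be of size $D\eta$.

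We choose $b$ so that $\dv(b^3D\eta)=0$ has a solution growing only like $|x_h|^\alpha$, with $\alpha$ small. A symmetry makes the origin a stagnation point of the associated Stokes flow. A local change of the bottom then makes the strain there equal to
\[
E=\operatorname{diag}(-1,-1,2).
\]
We cut this flow off at distance $\ep^{-7/8}$ and multiply it by $\ep$. The result is small in every Sobolev norm, yet it maintains a strain close to $\ep E$ for much longer than $\ep^{-1}$.

At the origin we add a tiny bump. In the slow time $\tau\approx\ep t$ its width decays like $e^{-\tau}$ and its slope grows like $e^{3\tau}$. Its nonlinear evolution is close to an explicit planar Stokes flow, which overturns. The bump must be amplified by a large power of $\ep^{-1}$, and general perturbations may grow faster than it does. We therefore correct the ansatz to arbitrarily high order while the bump is small. Near the origin the corrections are found with the sharp growth rate, and away from it they are controlled by gravity. A stability estimate in Lagrangian coordinates, with a crude growth rate that is uniform in the width of the bump, finishes the proof.

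Several ingredients have well-known sources. Small exponents $\alpha$ for coefficients depending on the angle go back to Piccinini and Spagnolo \cite{PS}. The growth of folds on a compressed viscous surface was observed by Biot \cite{Bi}, and small scale creation at a stagnation point fixed by symmetry is the theme of \cite{KS}. The planar flow belongs to the class of conformal-map solutions of Hopper \cite{Ho} and of Howison and Richardson \cite{HR}. Combining a high-order approximation with a crude stability estimate is Grenier's method \cite{Gr}. Section \ref{secap} uses Alinhac's good unknown \cite{Al}, as does \cite{W}, and treats the pressure by an integration by parts in time, as in \cite{CS1,GTinf}.

\subsection{Notation}
The norms of $H^k$ in the bulk and on the surface are $\|\cdot\|_k$ and $|\cdot|_k$. All objects depend on a small parameter $\ep$, which is chosen last. We write $A\ls B$ for $A\le CB$, and $A\la B$ for $A\le C|\log\ep|^CB$. Here $C$ is independent of $\ep$ and $t$, but may depend on the other parameters and on the number of derivatives. A constant is \emph{universal} if it depends only on $b$. We put
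\[
h=\ep^{1/100}.
\]
We fix a radial cutoff $\chi$ with $0\le\chi\le1$, equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$, and we put $\vartheta(x_3)=\chi(4x_3)$. An object is \emph{symmetric} if it is invariant under the rotation by $2\pi/3$ about the $x_3$-axis and under the reflection $x_2\mapsto-x_2$.

\section{Preliminaries}

In this section $b\ge1$ is bounded together with all its derivatives, and $-5/\ep\le t\le\ep^{-1}\log^2\ep$.

\subsection{Perturbed linear form}
We identify a triple $\bO=(\eta,u,p)$, where $u=0$ on $\Sigma_b$, with the perturbation $(\vartheta\eta e_3,u,p)$ of a state. We write $\N(\bO)$ for the value of $\N$ at the rest state $(x,0,0)$ plus $\bO$. Without inertia, the linearization at rest is
\[
\cL\bO=\big(-\dv\T(u,p),\ \dv u,\ \T(u,p)e_3+\eta e_3,\ \dt\eta-u_3\big).
\]
For $R=(R_1,\dots,R_4)$ define
\[
\|\bO\|_{X^k}=\|u\|_k+\|p-\eta\|_k+|D\eta|_k+|\eta|_{L^\infty},\qquad
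\|R\|_{Y^k}=\|R_1\|_k+\|R_2\|_k+|R_3|_k+|R_4|_k .
\]
Let $\sh\in\{1,h\}$, and let $\mu(t)>0$ be nondecreasing. We write $\bO\in\X_\sh(\mu)$ if
\[
\|(\ep^{-1}\dt)^j\bO\|_{X^k}\la\mu\,\sh^{-k}\quad\text{for all }j,k.
\]
The class $\Y_\sh(\mu)$ is defined in the same way with $Y^k$.

\subsection{Linear estimates}

\begin{lem}\label{outer}
Let $R\in\Y_\sh(\mu)$ vanish for $t\le t_0$. Then $\cL\bO=R$ has a solution that vanishes for $t\le t_0$ and satisfies
\[
\bO\in\X_\sh(\ep^{-3/4}\sh^{-4}\mu),\qquad |(\ep^{-1}\dt)^j\eta|_0\la\ep^{-1}\sh^{-1}\mu .
\]
The solution is symmetric if $b$ and $R$ are.
\end{lem}

\begin{proof}
Since $\cL$ commutes with $\dt$, it is enough to treat $j=0$. We subtract the solution of the traction problem \eqref{traction} with data $(R_1,R_2,R_3)$. This reduces us to $R=(0,0,0,f)$, where $|f|_k\ls\|R\|_{Y^k}$ for $k\ge1$. Put $f_k(t)=\sup_{t'\le t}|f(t')|_k$.

For $\eta\in L^2$ let $(u,p)$ solve \eqref{traction} with data $(0,0,-\eta e_3)$, and set $\mathcal K\eta=-u_3|_\Sigma$. The operator $\mathcal K$ is bounded and symmetric on $L^2$, and $\int_\Sigma\eta\mathcal K\eta=\frac12\|\sg u\|_0^2$. We solve $\dt\eta+\mathcal K\eta=f$ by Duhamel's formula. Since $\|\mathcal K^{1/2}e^{-t\mathcal K}\|\le t^{-1/2}$, we get
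\begin{equation}\label{low}
|\eta|_0\la\ep^{-1}f_0,\qquad \|u\|_1\la\ep^{-1/2}f_0 .
\end{equation}
Testing the Stokes system with the solenoidal fields $(\vartheta'\psi,-\vartheta\dv\psi)$, $\psi\in H^2(\R^2;\R^2)$, gives $|D\eta|_{-2}\ls\|u\|_1$.

Let $Q=1-\chi(D)$, and let $u^\flat$ be the Stokes flow in the half-space with traction $-Q\eta\,e_3$. In the slab $-1<x_3<0$, the field $\langle D\rangle^{-1}(Qu-u^\flat)$ is a Stokes flow with zero traction on $\Sigma$, and its $H^1$ norm is $\ls\|u\|_1$. By local regularity and \eqref{half},
\[
\big|Q\mathcal K\eta-\tfrac12|D|^{-1}Q\eta\big|_k\ls\|u\|_1\quad\text{for every }k.
\]
For frequencies $|\kappa|\ge1$ we have $e^{-t/(2|\kappa|)}\ls|\kappa|^2(1+t)^{-2}$. Duhamel's formula for $Q\eta$ therefore gives $|Q\eta|_{k+1}\ls f_{k+3}+\sup_{t'\le t}\|u\|_1$, and so $|D\eta|_k\la\ep^{-1/2}f_{k+3}$.

The pair $(u,p-\eta)$ solves \eqref{traction} with data $(-\nab\eta,0,0)$, so $\|u\|_{k+2}+\|p-\eta\|_{k+1}\ls|D\eta|_k$. Finally, $|\eta|_{L^\infty}\ls|\eta|_0^{1/2}|D^2\eta|_0^{1/2}\la\ep^{-3/4}f_4$.
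\end{proof}

\subsection{Nonlinear estimates}

\begin{lem}\label{outerN}
If $\bO_0\in\X_\sh(\ep^{0.99})$ and $\bO\in\X_\sh(\mu)$ with $\mu\le\ep^{0.99}$, then
\[
\N(\bO_0+\bO)-\N(\bO_0)-\cL\bO\in\Y_\sh(\ep^{0.99}\sh^{-6}\mu).
\]
In particular, if $\cL\bO=R\in\Y_\sh(\mu')$ as in Lemma \ref{outer}, with $\mu'\le\ep^{1.8}$, then this remainder lies in $\Y_\sh(h\mu')$.
\end{lem}

\begin{proof}
By the Piola identity, $p$ enters $\N_1$ only through $\nab p$. It enters $\N_3$ only through $p-\eta$, and $\N_4=\dt\eta-u_3+u_h\cdot D\eta$. So $\N-\cL$ consists of $\dt u$, which gains a factor $\ep$, and of nonlinear terms. Each nonlinear term contains a factor $u$, $p-\eta$ or $D\eta$, possibly differentiated. We put that factor in $L^2$ and the others in $L^\infty$. Derivatives, traces and Sobolev embedding cost at most $\sh^{-6}$. The last claim follows from $\ep^{0.99-3/4}h^{-10}\le h$.
\end{proof}

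\section{The bottom and the long wave}

\subsection{Construction of the bottom}

\begin{prop}\label{bottom}
There are $\alpha\in(0,1/100]$, a symmetric $b$ with the bounds in Theorem \ref{main}, and symmetric time-independent triples $\bO_L=(\eta_L,V_L,P_L)$ for large $L$, such that for every $k$
\[
\|\bO_L\|_{X^k}\ls L^\alpha,\qquad|\eta_L|_0\ls L^{1+\alpha},\qquad\|\cL\bO_L\|_{Y^k}\ls L^{\alpha-1},\qquad\nab V_L(0)=E .
\]
The functions $V_L$, $D\eta_L$ and $P_L-\eta_L$ are bounded in $C^k$, uniformly in $L$.
\end{prop}

\begin{proof}
We first look for a slowly growing solution of the rigid-lid problem \eqref{lid} with zero force and $\p_3V_3(0)\ne0$. Let $(r,\theta)$ be horizontal polar coordinates.

\emph{Step 1: a potential with slow growth.} Let $\beta(\theta)\ge1$ be smooth, even and $2\pi/3$-periodic. We take it equal to $1$ on $[\pi/9,2\pi/9]$ and to a large constant $\beta_0$ on $[0,\pi/18]\cup[5\pi/18,\pi/3]$. Let $\alpha^2$ be the first positive eigenvalue of
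\[
-(\beta^3\Theta')'=\alpha^2\beta^3\Theta
\]
on even $2\pi/3$-periodic functions. A test function that varies only on $[\pi/9,2\pi/9]$ gives $\alpha^2\ls\beta_0^{-3}$. So we may arrange $\alpha\le1/100$.

Let $b_1\ge1$ be smooth and symmetric, with $b_1=1$ for $r\le1$ and $b_1=\beta$ for $r\ge2$. The Lax--Milgram lemma gives a symmetric solution of $\dv(b_1^3D\Psi)=0$ of the form $\Psi=(1-\chi)r^\alpha\Theta+\Psi'$ with $D\Psi'\in L^2$. Here we use that the source for $\Psi'$ has compact support and zero integral, because $\int\beta^3\Theta\,d\theta=0$. Interior estimates give $|D^k\Psi|\ls(1+r)^{\alpha-k}$.

The function $\Psi$ is not constant, since $D(r^\alpha\Theta)$ is not square integrable at infinity. It is harmonic in the unit disc and even in $x_2$. By unique continuation, $\p_1\Psi$ does not vanish identically on the segment $\{|x_1|<1/2,\ x_2=0\}$.

\emph{Step 2: the Stokes flow.} For large $A$ put $b=b_1(\cdot/A)$, $P^0=\Psi(\cdot/A)$ and
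\[
V^0_h=\tfrac12(x_3^2-b^2)DP^0,\qquad V^0_3=-\dv_h\int_{-b}^{x_3}V_h^0 .
\]
This field is solenoidal and satisfies the boundary conditions in \eqref{lid}, because $V^0_3|_\Sigma=\frac13\dv(b^3DP^0)=0$. The force $-\Delta V^0+\nab P^0=-(\Delta_hV_h^0,\Delta V_3^0)$ and its derivatives are $O(A^{-2}(1+r/A)^{\alpha-2})$, hence $O(A^{-1})$ in $H^k$. Lemma \ref{stokes} gives a symmetric solution $(V,P)$ of \eqref{lid} with zero force and
\begin{equation}\label{VV0}
\|V-V^0\|_k+\|\nab(P-P^0)\|_k\ls A^{-1}.
\end{equation}

Let $S=\{|x_1|<A/2,\ x_2=0,\ x_3=-1\}$. The norm of $\p_3V_1^0=-\p_1P^0$ in $L^2(S)$ is a positive multiple of $A^{-1/2}$. By \eqref{VV0}, $\p_3V_1\not\equiv0$ on $S$ for large $A$. By symmetry, $\p_3V_2=0$ on $S$.

\emph{Step 3: an adjoint flow.} Take a radial $j\in C_c^\infty(\{|x|<1/2\})$ with $\int j=1$ and $\int|x|^2j=0$. Then $\int jf=f(0)$ for biharmonic $f$. Let $G$ solve \eqref{lid} with force $-\p_3j\,e_3$.

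Suppose that $W\in H^2$, with pressure gradient in $L^2$, solves \eqref{lid} with zero force, except that $W$ may take nonzero horizontal values on the flat part of the bottom. Then $W$ extends across $\Sigma$ by reflection, and $\p_3W_3$ is even and biharmonic. Green's formula gives
\begin{equation}\label{recip}
\p_3W_3(0)=2\int_{\Sigma_b}\p_3G_h\cdot W_h .
\end{equation}

By the uniform bounds in Lemma \ref{stokes}, as $A\to\infty$ the field $G$ converges smoothly on compact sets to the unique solution $G^\infty$ for $b\equiv1$. This solution is invariant under all horizontal rotations and reflections. For $b\equiv1$ we apply \eqref{recip} to the field with horizontal Fourier transform
\[
\hat W=\hat\psi(\kappa)\big(i\kappa\phi',|\kappa|^2\phi\big),\qquad\phi(x_3)=\sinh(|\kappa|x_3)-x_3\tanh|\kappa|\cosh(|\kappa|x_3).
\]
Here $0\le\hat\psi\in C_c^\infty(\R^2\setminus0)$ is radial and nonzero. We have $\phi(0)=\phi''(0)=\phi(-1)=0$ and $\phi'(0)>0$, so $\p_3W_3(0)\neq0$. Hence the radial field $\p_3G_h^\infty$ is not identically zero on the bottom. It follows that $\p_3G_1\not\equiv0$ on $S$ for large $A$.

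Fix such an $A$. Both $V$ and $G$ are analytic up to the flat part of the bottom \cite[Chapter 6]{Mo}. Therefore $\p_3V_h\cdot\p_3G_h\ne0$ at some point of $S$.

\emph{Step 4: a nonzero strain.} Let $0\le\dot b\in C_c^\infty$ be nonzero, symmetric and supported close to that point and its images. Consider the bottom $b+\varsigma\dot b$ for small $\varsigma$. Pull \eqref{lid} back to $\Omega$ by a symmetric, compactly supported deformation near the bottom, using the Piola transform for the velocity. We look for a solution equal to $V$ plus a solenoidal $H^1$ field. This is a coercive problem on a fixed space, and its coefficients and source depend smoothly on $\varsigma$. So its solution $V^\varsigma$ is smooth in $\varsigma$.

The Eulerian derivative $W=\p_\varsigma V^\varsigma|_{\varsigma=0}$ is admissible in \eqref{recip}, with $W=\dot b\,\p_3V$ on $\Sigma_b$. Hence
\[
\p_\varsigma\p_3V_3^\varsigma(0)|_{\varsigma=0}=2\int_{\Sigma_b}\dot b\,\p_3V_h\cdot\p_3G_h\neq0 .
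\]
We fix a small $\varsigma>0$ with $\p_3V_3^\varsigma(0)\ne0$, rename the bottom $b$, and normalize the solution $(V,P)$ so that $\p_3V_3(0)=2$. Symmetry and incompressibility then give $\nab V(0)=E$. The slope of $b$ is $O(A^{-1}+\varsigma)$.

\emph{Step 5: truncation.} Put $\eta_*=(P-2\p_3V_3)|_\Sigma$ and $\chi_L=\chi(x_h/L)$. Up to the normalization, $V-V^0$ and $\nab(P-P^0)$ are still in every $H^k$ outside a compact set. Therefore $P-\eta_*\in H^k$ and $|\eta_*|\ls(1+r)^\alpha$. Also, $V$ and $D\eta_*$ are bounded in $C^k$ and are $O(L^\alpha)$ in $H^k(\{r<2L\})$. Set
\[
\eta_L=\chi_L\eta_*,\qquad P_L=\chi_LP,\qquad V_L=\chi_LV+\tfrac12(x_3^2-b^2)\eta_*\nab\chi_L .
\]
The two boundary components of $\cL\bO_L$ vanish. In the first component, the last term of $V_L$ turns $P\nab\chi_L$ into $(P-\eta_*)\nab\chi_L$. Every remaining term is supported in $L\le r\le2L$. It is $O(L^{-1})$ times a derivative, possibly of order zero, of $V$, $D\eta_*$, $P-\eta_*$ or $L^{-1}\eta_*$. This proves all the bounds.
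\end{proof}

\subsection{The long wave}
From now on $b$ is fixed as above, and $L=\ep^{-7/8}$.

\begin{prop}\label{long}
For every $M$ there is a symmetric triple $\bO_b=(\eta_b,u_b,p_b)$ such that
\[
\bO_b-\ep\bO_L\in\X_1(\ep^{1.1}),\qquad|(\ep^{-1}\dt)^j\eta_b|_0\la\ep^{0.1},
\]
and $\N(\bO_b)\in\Y_1(\ep^M)$ for $t\ge-3/\ep$.
\end{prop}

\begin{proof}
We have $\ep\bO_L\in\X_1(\ep^{0.99})$. Proposition \ref{bottom} and Lemma \ref{outerN} give $R=\N(\ep\bO_L)\in\Y_1(\ep^{1.86})$. Let $\chi_1(\ep t)$ vanish for $\ep t\le-4$ and equal $1$ for $\ep t\ge-3$. Starting from $\bO=\ep\bO_L$, we repeatedly add to $\bO$ the solution $\bO'$ of $\cL\bO'=(1-\chi_1)R-\N(\bO)$ given by Lemma \ref{outer}. By Lemma \ref{outerN}, each step reduces the right side by the factor $h$. We stop after finitely many steps.
\end{proof}

Let $\bU_b$ be the corresponding state. Put
\[
s(t)=-\p_1u_{b,1}(0,t),\qquad c(t)=\eta_b(0,t),\qquad\bU_\aff=(x+ce_3,\ \dot ce_3+sEx,\ c+4s).
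\]
Then $|(\ep^{-1}\dt)^j(s-\ep)|\la\ep^{1.1}$. For a state near the origin we call $(\Xi,\sv,\spp)=\bU-\bU_\aff$ its \emph{deviation}.

In $\{|x|<1/4\}$, the deviation of $\bU_b$ is $O(\ep)$ together with all its derivatives in $x$ and $\ep t$. Symmetry, and the equations $\N_2,\N_3,\N_4=O(\ep^M)$ at the origin, give
\begin{equation}\label{jet}
\Xi_b,\ \nab\Xi_b,\ \sv_b,\ \nab\sv_b,\ \spp_b=O(\ep^{M-1})\quad\text{at }x=0,\ t\geq-3/\ep.
\end{equation}
The same holds for the derivatives of these quantities in $\ep t$.

\section{The short wave}

\subsection{Scales and function classes}
Let $N\ge2$ and $K_1\ge1$ be constants, to be chosen in Section \ref{secpf}. Put
\begin{gather*}
\Lambda=\ep^{-N},\qquad\ell_0=\ep^6\Lambda^{-6},\qquad\tau=\int_0^ts,\\
\ell=\ell_0e^{-\tau},\qquad\sigma=\ell_0^{K_1}e^{3\tau},\qquad a=\sigma\ell^{3/2}.
\end{gather*}
The short wave will have width $\ell$, length $\Lambda\ell$ and slope of order $\sigma$. Note that $a$ is increasing. Define $\tau_1$ and $\tau_*$ by $\sigma(\tau_1)=h$ and $\sigma(\tau_*)=12$, and let $\ell_*=\ell(\tau_*)$. We work on $-2\le\tau\le\tau_*$, which lies in the time interval of Section 3 because $\tau_*\ls|\log\ep|$. We take $M$ so large that $\ep^{M-1}\le\ell_*^4$. Set
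\[
x'=x/\ell,\qquad Z=s^{-1}\dt-x\cdot\nab,\qquad\rho=\ell+\operatorname{dist}\big(x,\{x_1=x_3=0,\ |x_2|\le2\Lambda\ell\}\big).
\]
Thus $Z$ is $\p_\tau$ at fixed $x'$, and $\rho/\ell$ depends only on $x'$.

For $f$ on the lower half-space ($d=3$) or on $\Sigma$ ($d=2$), we write $f\in\I^\nu(\mu)$ if
\[
\|\rho^{k-\nu-d/2}\nab^kZ^jf\|_{L^2}\la\mu a\quad\text{for all }j,k.
\]
A derivative lowers $\nu$ by one. The trace and Sobolev inequalities on balls of radius $\rho/4$ show that traces preserve $\I^\nu(\mu)$, and that $\rho^k|\nab^kZ^jf|\la\mu a\rho^\nu$. We use the following classes of perturbations and residuals:
\begin{align*}
\cP(\mu):&\quad\Xi\in\I^{-1/2}(\mu)\cap\I^{-3/2}(\ep\mu),\quad\sv\in\I^{-1/2}(\ep\mu),\quad\spp\in\I^{-3/2}(\ep\mu);\\
\cR(\mu):&\quad R_1\in\I^{-5/2}(\ep\mu),\quad R_2,R_3\in\I^{-3/2}(\ep\mu),\quad R_4\in\I^{-1/2}(\ep\mu).
\end{align*}
We also write $(\Xi,\sv,\spp)\in\M(\kappa)$ if, for $|x|\le3h$ and all $j,k$,
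\[
\rho^k|\nab^kZ^j\Xi|\la\kappa\min(\rho,\ep),\qquad\rho^k|\nab^kZ^j\sv|\la\kappa\ep\rho,\qquad\rho^k|\nab^kZ^j\spp|\la\kappa\ep .
\]
By the Sobolev inequality,
\begin{equation}\label{incl}
\cP(\mu)\subset\M(\mu\sigma),\qquad\X_h(\mu)\subset\M\big(\mu h^{-2}\ep^{-1}\ell^{-1}\big).
\end{equation}
We have $|x|^2\ls(|x|+\Lambda^2\ell)\rho$. So by \eqref{jet} the deviation of $\bU_b$ is in $\M(h)$, and on $\{|x'|\le3\Lambda\}$ it obeys the bounds of $\M(\Lambda^2\ell_0)$.

\subsection{Nonlinear estimates}
We substitute $\dt=s(Z+x\cdot\nab)$ in \eqref{Ndef} and use $Fx\cdot\sC e_3=Jx_3$. In terms of the deviation, with $F=I+\nab\Xi$ and $\nab_\Phi u=(sE+\nab\sv)F^{-1}$, we obtain
\begin{equation}\label{Ndev}
\begin{aligned}
\N_1&=-\dv\mathsf S'+J\big(sZu+\nab_\Phi u\,(3sx_3e_3+\sv-sZ\Xi)\big),&\N_2&=\sC:(sE+\nab\sv),\\
\N_3&=\mathsf S'e_3+\Xi_3\sC e_3,&\N_4&=(sZ\Xi-\sv)\cdot\sC e_3,
\end{aligned}
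\end{equation}
where $\mathsf S'=(\nab_\Phi u+(\nab_\Phi u)^T-(4s+\spp)I)\sC$.

Let $\cL_\aff$ be the linearization of \eqref{Ndev} at $\bU_\aff$, with the inertial term $J(\cdots)$ omitted. At $\bU_\aff$ we have $\mathsf S'=\operatorname{diag}(-6s,-6s,0)$. Hence for $\bI=(\bar we_3,\ 2s\bar we_3+z,\ \spp)$ and $w=\bar w|_\Sigma$,
\begin{equation}\label{Laff}
\cL_\aff\bI=\big(-\dv\T(z,\spp),\ \dv z,\ \T(z,\spp)e_3+(6sDw,w),\ s(Zw-2w)-z_3\big).
\end{equation}

\begin{lem}\label{innerN}
Let $\kappa,\kappa'\ls1$. Let the deviation of $\bU$ be in $\M(\kappa)$, let $\bI\in\cP(\mu)\cap\M(\kappa)$ be supported in $|x|\le2h$, and let $\bM\in\M(\kappa')$. Suppose that $F^{-1}$ is bounded for the states $\bU+\theta\bI+\theta'\bM$, $0\le\theta,\theta'\le1$. Then $\cL_\aff\bI\in\cR(\mu)$, and
\begin{gather}
\N(\bU+\bI)-\N(\bU)-\cL_\aff\bI\in\cR((\kappa+\ep)\mu),\label{N1}\\
\N(\bU+\bI+\bM)-\N(\bU+\bI)-\N(\bU+\bM)+\N(\bU)\in\cR(\kappa'\mu).\label{N2}
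\end{gather}
\end{lem}

\begin{proof}
Each term of $\mathsf S'$, $\N_2$ and $\N_3$ is a smooth function of $\nab\Xi$ times one of $s$, $\nab\sv$, $\spp$, $\Xi_3$. These last factors are pointwise $\la\ep$. Each term of $\N_4$ is such a function times $\sv$ or $sZ\Xi$, which are $\la\ep\rho$.

Differentiate once in the direction $\bI$. We estimate the factor coming from $\bI$ in the weighted $L^2$ norm and all the others pointwise. By the Leibniz rule the result is in $\cR(\mu)$. The derivative of the inertial term is in $\I^{-3/2}(\ep^2\mu)$, and hence in $\I^{-5/2}(\ep^2\mu)$. A second differentiation, in a direction belonging to $\M(\kappa')$, gains the factor $\kappa'$ in every term. Taylor's formula gives \eqref{N1} and \eqref{N2}.
\end{proof}

\subsection{The overturning profile}
Define $\lambda\in[0,3]$, and functions of $\zeta=x_1'+ix_3'$, by
\[
\lambda+\lambda^2=\sigma\chi(x_2'/\Lambda),\qquad f(\zeta)=\zeta+\frac{4\lambda}{\zeta-i},\qquad g=\p_\tau f-\tfrac32f .
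\]
We have
\[
\frac{f(\zeta_1)-f(\zeta_2)}{\zeta_1-\zeta_2}=1-\frac{4\lambda}{(\zeta_1-i)(\zeta_2-i)}.
\]
In the closed lower half-plane the product $(\zeta_1-i)(\zeta_2-i)$ has modulus at least $1$ and is never a positive real number. By compactness, $f$ is bi-Lipschitz there, uniformly for $\lambda\in[0,3]$. For $\lambda=3$,
\begin{equation}\label{over}
f'(\sqrt3)=-\tfrac12-\tfrac{3\sqrt3}2i ,
\end{equation}
so the image domain overhangs.

We recall Goursat's representation. If $\phi,\psi$ are holomorphic in a complex variable $\mathsf z$, then $\phi-\mathsf z\overline{\phi_{\mathsf z}}-\overline\psi$ is a planar Stokes flow with pressure $-4\operatorname{Re}\phi_{\mathsf z}$. Its traction on a curve is a constant multiple of the tangential derivative of $\phi+\mathsf z\overline{\phi_{\mathsf z}}+\overline\psi$. Write $f^*(\zeta)=\overline{f(\bar\zeta)}$, and take
\[
\mathsf z=\ell f(\zeta),\qquad\phi=\tfrac12s\ell g,\qquad\psi=-\tfrac12s\ell\,(g^*+f^*g'/f').
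\]
For real $\zeta$ we then have $\phi+\mathsf z\overline{\phi_{\mathsf z}}+\overline\psi=0$. So the traction vanishes and the boundary velocity is $2\phi$. The only possible pole of $\psi$ in the lower half-plane is $\zeta=-i$. Its residue is a multiple of
\[
\p_\tau\lambda-\tfrac32\lambda+\lambda\Big(\frac{\p_\tau\lambda}{1+\lambda}-\frac32\Big)=\frac{\p_\tau(\lambda+\lambda^2)-3(\lambda+\lambda^2)}{1+\lambda}=0 .
\]

We now add the flow $(\frac s2y_1,-sy_2,\frac s2y_3)$ and the pressure $s$. These exert no stress in the $(y_1,y_3)$-plane. The boundary velocity in that plane becomes $\frac s2\ell f+2\phi=sZ(\ell f)$, which is the kinematic condition. For $\lambda=0$ we recover the velocity $sEx$ and the pressure $4s$. The deviation of this flow is given by $\Xi_2=\sv_2=0$ and
\begin{equation}\label{prof}
\begin{gathered}
\Xi_1+i\Xi_3=\ell(f-\zeta),\qquad\spp=-2s\operatorname{Re}(\p_\tau f'/f'),\\
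\sv_1+i\sv_3=\tfrac12s\ell\Big(f(\zeta)+g(\zeta)+g(\bar\zeta)+\big(f(\bar\zeta)-f(\zeta)\big)\overline{g'(\zeta)/f'(\zeta)}-\zeta+3\bar\zeta\Big).
\end{gathered}
\end{equation}
If $\lambda$ were independent of $x_2'$, it would solve \eqref{Ndev} exactly, apart from inertia and the gravity term $\Xi_3\sC e_3$.

Let $\bI_0$ be \eqref{prof} multiplied by $\chi(|\zeta|/\Lambda)$. It is supported in $|x'|\le3\Lambda$, and $\rho\sim\ell(1+|\zeta|)\ls\Lambda\ell$ on its support. From the formulas,
\begin{equation}\label{profb}
\rho^k\big(|\nab^kZ^j\Xi|+\ep^{-1}|\nab^kZ^j\sv|+\ep^{-1}\rho|\nab^kZ^j\spp|\big)\le C_{jk}\,\sigma\ell^2/\rho ,
\end{equation}
with universal $C_{jk}$. Each derivative in $x_2$ costs only $(\Lambda\ell)^{-1}$ instead of $\rho^{-1}$. In particular, $\bI_0\in\cP(\Lambda^{1/2})\cap\M(\sigma)$.

\begin{lem}\label{R0}
Let $\bU_0=\bU_b+\bI_0$. Then $R^0:=\N(\bU_0)-\N(\bU_b)\in\cR(\Lambda^{-1/2})$ for $-2\le\tau\le\tau_*$.
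\end{lem}

\begin{proof}
By \eqref{N2}, replacing $\bU_b$ with $\bU_\aff$ changes $R^0$ by an element of $\cR(\Lambda^{5/2}\ell_0)$. The terms of $\N(\bU_\aff+\bI_0)-\N(\bU_\aff)$ that do not cancel are of three kinds:
\begin{itemize}
\item terms containing an $x_2$-derivative of $\bI_0$;
\item terms supported in $|\zeta|\sim\Lambda$, where $\ell/\rho\sim\Lambda^{-1}$;
\item gravity and inertia, for which we use $\ell\le\ep\Lambda^{-1}$.
\end{itemize}
By \eqref{profb}, in each case
\[
\rho|R_1|+|R_2|+|R_3|+\rho^{-1}|R_4|\ls\ep\sigma\Lambda^{-1}\ell/\rho ,
\]
and the same bound holds after applying $\rho^k\nab^kZ^j$. Over the support, $\int\rho^{-2}dx$ and $\int_\Sigma\rho^{-1}dx_h$ are $\ls\Lambda\ell\log\Lambda$. The norms defining $\cR$ are therefore $\la\ep\sigma\ell^{3/2}\Lambda^{-1/2}$.
\end{proof}

\subsection{Linear estimates with the sharp growth rate}

\begin{lem}\label{inner}
Let $R\in\cR(\mu)$ be supported in $|x|\le3h$ and vanish for $\tau\le-1$. Then there is $\bI\in\cP(\mu)$, supported in $|x|\le2h$ and vanishing for $\tau\le-1$, such that $\cL_\aff\bI+R\in\Y_h(h\mu a)$.
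\end{lem}

\begin{proof}
We first solve $\cL_\aff\bI=-R$ exactly in the half-space.

\emph{Step 1: the Stokes problem.} Consider \eqref{traction} in the half-space, with data of the classes of $R_1,R_2,R_3$. By the Lax--Milgram lemma and Lemma \ref{hardy}, it has a unique solution in $\dot H^1\times L^2$, and
\[
\|z/\rho\|_0+\|\nab z\|_0+\|\spp\|_0\la\|\rho R_1\|_0+\|R_2\|_0+|\rho^{1/2}R_3|_0 .
\]
Local regularity on balls of radius $\rho/8$ gives the bounds for $\rho^k\nab^k$. In the variables $x'$ the operator and the weight do not depend on time, and this gives the bounds for $Z^j$. So $z\in\I^{-1/2}(\ep\mu)$ and $\spp\in\I^{-3/2}(\ep\mu)$. The same argument shows that the harmonic extension $f\mapsto\bar f$ preserves $\I^{-1/2}(\mu)$.

\emph{Step 2: the surface equation.} Let $z^R$ be the solution with data $-(R_1,R_2,R_3)$. By \eqref{half}, the additional traction $-(6sDw,w)$ changes $z_3|_\Sigma$ by $-\frac12|D|^{-1}w$. In the variables $(x',\tau)$, the last equation in \eqref{Laff} therefore becomes
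\begin{equation}\label{weq}
\p_\tau w-2w+\gamma|D'|^{-1}w=f,\qquad\gamma=\frac\ell{2s},\qquad f=\frac{z^R_3-R_4}s\in\I^{-1/2}(\mu),
\end{equation}
where $D'$ is the horizontal gradient in $x'$. Its solution is
\[
w(\tau)=\int_{-1}^\tau e^{2(\tau-\tau')}\exp\Big(-|D'|^{-1}\int_{\tau'}^\tau\gamma\Big)f(\tau')\,d\tau' .
\]
The same formula holds for the harmonic extensions, on each plane $x_3'=\text{const}$.

In the variables $x'$, the weighted norms of $\nab\bar f$ are $\la\mu a\ell^{-1/2}$, which is a constant multiple of $e^{2\tau}$. Every derivative of $\nab\bar w$ is, up to sign, a horizontal derivative of one of its components, because $\bar w$ is harmonic. Lemma \ref{mult} thus shows that $\nab\bar w$ obeys the same bounds as $\nab\bar f$, up to a factor $\tau_*+1\la1$.

To treat time derivatives, divide \eqref{weq} by $\gamma$ and differentiate $j$ times. Then $\p_\tau^jw$ solves \eqref{weq} with $-2$ replaced by $-2+j\gamma\p_\tau\gamma^{-1}\ge-2$. The source is a bounded combination of $\p_\tau^if$, $i\le j$, and $\p_\tau^iw$, $i<j$. Induction and Lemma \ref{hardy} give $\bar w\in\I^{-1/2}(\mu)$. The equation itself now shows that
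\[
\bar k:=\tfrac12|D|^{-1}\bar w=s(\bar f+2\bar w-Z\bar w)\in\I^{-1/2}(\ep\mu).
\]
Hence $\bar w=2\p_3\bar k\in\I^{-3/2}(\ep\mu)$. So $(6sDw,w)\in\I^{-3/2}(\ep\mu)$, and Step 1 completes an exact solution in $\cP(\mu)$.

\emph{Step 3: localization.} Multiply this solution by $\chi(x/h)$. The resulting error lies in $\cR(\mu)$ and is supported in $h\le|x|\le3h$. There $\rho\sim h$ and $\dt=s(Z+x\cdot\nab)$. So the error lies in $\Y_h(\ep h^{-1}\mu a)\subset\Y_h(h\mu a)$.
\end{proof}

\subsection{The approximate solution}
Let $\hat\I^\nu(\mu)$ be defined like $\I^\nu(\mu)$, but on $\Omega$ or $\Sigma$, and with
\[
\hat\rho=\min(\rho,h),\qquad\hat Z=s^{-1}\dt-\chi(x/3h)\,x\cdot\nab
\]
in place of $\rho$ and $Z$. Put $\mu_0=\Lambda^{-1/2}$.

\begin{prop}\label{approx}
For every $M'$ there is a state
\[
\bU^a=\bU_b+\bI_0+\bI+\bO+(0,u^\sharp,0),\qquad0\le\tau\le\tau_*,
\]
with the following properties. We have $\bI\in\cP(\mu_0)$, supported in $|x|\le2h$, and $\bO\in\X_h(\ep^{-0.8}\mu_0a)$. The height function of $\bO$ is $\la\ep^{-2}a$ in $L^2$, together with its derivatives in $\ep t$. Moreover $\N_4(\bU^a)=0$, and
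\begin{equation}\label{res}
u^\sharp\in\hat\I^{-1/2}(\mu),\qquad\N_1(\bU^a)\in\hat\I^{-5/2}(\mu),\qquad\N_2(\bU^a),\ \N_3(\bU^a)\in\hat\I^{-3/2}(\mu).
\end{equation}
Here $\mu=\ep^{-1}\mu_0$ on the whole interval, and $\mu=\ep^{M'}$ for $\tau\le\tau_1-1$.
\end{prop}

\begin{proof}
\emph{Step 1: iteration for $\tau\le\tau_1$.} On this interval $\sigma\le h$. Let $\chi_0(\tau)$ vanish for $\tau\le-1$ and equal $1$ for $\tau\ge-1/2$, and put $\mu_n=h^n\mu_0$. We construct states $\bU_n=\bU_0+\bI^n+\bO^n$, with $\bI^n$ and $\bO^n$ in the classes stated for $\bI$ and $\bO$, such that
\begin{equation}\label{iter}
\N(\bU_n)-\N(\bU_b)-(1-\chi_0)R^0=R^{\rm in}+R^{\rm out},\qquad R^{\rm in}\in\cR(\mu_n),\quad R^{\rm out}\in\Y_h(\mu_na).
\end{equation}
Both residuals will vanish for $\tau\le-1$, and $R^{\rm in}$ will be supported in $|x|\le3h$. For $n=0$ this is Lemma \ref{R0}.

Given \eqref{iter}, take $\bI'$ from Lemma \ref{inner} applied to $R^{\rm in}$. Solve $\cL\bO'=-R^{\rm out}$ by Lemma \ref{outer}. Then $\bI'\in\cP(\mu_n)$ and $\bO'\in\X_h(\ep^{-0.8}\mu_na)$. By \eqref{incl} and $\ell^{1/2}\ls\ep^3\Lambda^{-3}$, we have $\bO'\in\M(\ep\Lambda^{-3}\mu_n)$. The deviation of $\bU_n+\bO'$ is in $\M(h)$. Put $\bU_{n+1}=\bU_n+\bI'+\bO'$. The difference $\N(\bU_{n+1})-\N(\bU_n)$ is the sum of three terms.
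\begin{enumerate}
\item The term $\N(\bU_{n+1})-\N(\bU_n+\bO')$. By \eqref{N1} and Lemma \ref{inner}, it equals $-R^{\rm in}$ modulo $\cR(h\mu_n)+\Y_h(h\mu_na)$.
\item The term $\N(\bO_b+\bO^n+\bO')-\N(\bO_b+\bO^n)$. By Lemma \ref{outerN}, it equals $-R^{\rm out}$ modulo $\Y_h(h\mu_na)$.
\item The second difference of $\N$ at $\bU_b+\bO^n$ in the directions $\bI_0+\bI^n\in\cP(\Lambda^{1/2})$ and $\bO'$. It is supported in $|x|\le2h$, and it lies in $\cR(h\mu_n)$ by \eqref{N2}.
\end{enumerate}
This proves \eqref{iter} for $n+1$.

\emph{Step 2: switching off the corrections.} Fix a large $n$. Let $\bI$ and $\bO$ be $\bI^n$ and $\bO^n$, multiplied by a cutoff in $\tau$ that equals $1$ for $\tau\le\tau_1-1$ and $0$ for $\tau\ge\tau_1$. We split $\N(\bU_0+\bI+\bO)-\N(\bU_0)$ into three terms as above. This shows that it lies in $\cR(\mu_0)+\Y_h(h^{-1}\mu_0a)$. When the time derivative in $\cL$ falls on the cutoff, we use the $L^2$ bound for the height in Lemma \ref{outer}.

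By Lemma \ref{hardy}, the components of an element of $\Y_h(\mu'a)$ lie in the classes $\hat\I^\nu(h^{-2}\mu')$ for $\nu=-\frac52,-\frac32,-\frac32,-\frac12$ respectively. We now take $n$ and $M$ large. Then $\N(\bU_0+\bI+\bO)$ satisfies the bounds in \eqref{res}, and $\N_4\in\hat\I^{-1/2}(\mu)$.

\emph{Step 3: the kinematic condition.} Let $\tilde\rho(x_h,t)\sim\hat\rho|_\Sigma$ be a smooth weight with $\hat\rho^k|D^k\hat Z^j\tilde\rho|\ls\hat\rho$. Put
\[
u^\sharp=\N_4(x_h,t)\,\chi(x_3/\tilde\rho)\,\sC e_3/|\sC e_3|^2 .
\]
Adding $u^\sharp$ to the velocity makes $\N_4$ vanish. The matrices $F$, $F^{-1}$ and $\ep^{-1}\nab u$ are $\la1$, together with all their derivatives $\hat\rho^k\nab^k\hat Z^j$. So $u^\sharp\in\hat\I^{-1/2}(\mu)$, and the other components of $\N$ keep their bounds.
\end{proof}

\section{A priori estimates}\label{secap}

In this section we compare a regular solution with a general smooth state $\bU^a$ on $[0,T]$, where $T\le\ep^{-2}$ and $\N_4(\bU^a)=0$. Let $\mathcal D=\Phi^a(\Omega,t)$ and $\Gamma=\Phi^a(\Sigma,t)$. Let $U,P$ be the Eulerian velocity and pressure of $\bU^a$, and put $D_t=\dt+U\cdot\nab$. Then $\Gamma$ moves with $U$, and
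\[
D_tU-\dv\T(U,P)=R_1,\quad\dv U=R_2\quad\text{in }\mathcal D,\qquad\T(U,P)n+y_3n=R_3\quad\text{on }\Gamma .
\]
Norms are now taken on $\mathcal D$ and $\Gamma$. For a length $\ell_*\le\ep$ we write $\|f\|_{k,*}=\sum_{j\le k}\ell_*^j\|\nab^jf\|_0$, and likewise $|f|_{k,*}$.

Let $m(t)$ satisfy $1\le m\le\ep^{-1}$ and $0\le\dot m\le4\ep m$. We assume that there are a constant $C_*$ and a function $H$, with $H=y_3$ on $\Gamma$, such that:
\begin{itemize}
\item[(H1)] $\Phi^a$ is $C_*$-bi-Lipschitz, and $\ell_*^k|\nab^{k+1}\Phi^a|\le C_*$ for $k\le4$.
\item[(H2)] $\ell_*^k\big(|\nab^kD_t^j\nab U|+|\nab^kD_t^j(P-H)|+\ep|\nab^kD_t^j\nab H|\big)\le C_*\ep$ for $j,k\le2$.
\item[(H3)] $\|\nab H\|_{L^\infty+L^3}+|n-e_3|_{L^\infty+L^2}\le C_*\ep$, and $\big\||\nab^2U|f\big\|_0\le C_*\ep m\|f\|_1$ for all $f$.
\end{itemize}
Since $U=0$ on $\Sigma_b$, (H2) gives $|D_t^jU|+|\nab D_t^jU|\ls\ep$ for $j\le2$. In this section the implicit constants depend only on $b$ and $C_*$. We measure the residual by
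\begin{multline*}
\mathfrak r=\sup_{\|\varphi\|_1\le1}\sum_{j\le1}\Big(\int_{\mathcal D}|D_t^jR_1||\varphi|+\int_\Gamma|D_t^jR_3||\varphi|\Big)+\sum_{j\le2}\|D_t^jR_2\|_0\\
+\ell_*\|R_1\|_{1,*}+\|R_2\|_{2,*}+\ell_*^{1/2}|R_3|_{2,*}.
\end{multline*}

\subsection{The Lagrangian difference}
Take a regular solution on $[0,T']$, $T'\le T$, with initial domain $\mathcal D(0)$ and Eulerian fields $u,p$. A particle that $U$ carries to $y$ at time $t$ is carried by $u$ to a point which we call $y+\xi(y,t)$. Put
\[
v=D_t\xi=u(y+\xi)-U,\qquad q=p(y+\xi)-P .
\]
Then $\xi=0$ at $t=0$, and $\xi=v=0$ on $\Sigma_b$. Let $J_\xi$ and $\sC_\xi$ be the determinant and the cofactor matrix of $I+\nab\xi$. Let $\nab_\xi w=\nab w(I+\nab\xi)^{-1}$, and define $\sg_\xi$ and $\dv_\xi$ accordingly. The measure $J_\xi\,dy$ is transported by $U$, and
\begin{equation}\label{constraint}
\dv_\xi(U+v)=0 .
\end{equation}
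We write $P=\tilde P+H$ and use $\dv(H\sC_\xi)=\sC_\xi\nab H$. Subtracting the two weak formulations, we get, for $\varphi\in H^1$ vanishing on $\Sigma_b$,
\begin{multline}\label{weak}
\int_{\mathcal D}J_\xi D_tv\cdot\varphi+(\sg_\xi v-qI)\sC_\xi:\nab\varphi+\int_\Gamma\xi_3\sC_\xi n\cdot\varphi\\
=-\int_{\mathcal D}\big(\mathsf G:\nab\varphi+(\mathsf f+R_1)\cdot\varphi\big)-\int_\Gamma R_3\cdot\varphi ,
\end{multline}
where
\[
\mathsf G=(\sg_\xi U-\tilde PI)\sC_\xi-\T(U,\tilde P),\qquad\mathsf f=(J_\xi-1)D_tU+(\sC_\xi-I)\nab H .
\]
Define
\begin{multline*}
\mathcal G(t)^2=\sup_{[0,t]}\big(\|\nab\xi\|_{2,*}^2+\|\nab v\|_{1,*}^2+\|q\|_0^2+\|D_tv\|_0^2\big)\\
+\int_0^t\big(\|\nab v\|_{2,*}^2+\|q\|_{2,*}^2+\|D_tv\|_1^2\big).
\end{multline*}

\subsection{The stability estimate}

\begin{prop}\label{stab}
There is a constant $C_0=C_0(b,C_*)$ such that the following holds for small $\ep$. Put
\[
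\omega(t)=\ep^{20}\ell_*^{3/2}\exp\Big(-C_0\ep\int_t^Tm\Big).
\]
Suppose that $\mathfrak r\le\omega$ on $[0,T]$, and that $\|v\|_1+\|D_tv\|_0+\|q\|_0\le\omega$ at $t=0$. Then $\mathcal G\le\ep^{-10}\omega$ on $[0,T']$. In particular,
\begin{equation}\label{close}
\sup_{[0,T']}\|\nab\xi\|_{L^\infty}+\Big(\int_0^{T'}\|\nab v\|_{L^\infty}^2\Big)^{1/2}\ls\ep^{10}.
\end{equation}
\end{prop}

\begin{proof}
At $t=0$ the elliptic estimate \eqref{ell} below gives $\mathcal G(0)\ls\omega(0)$. By continuity, it suffices to assume $\mathcal G\le\ep^{-10}\omega$ on $[0,t]$ and to improve this bound. The assumption gives
\begin{equation}\label{boot}
\ell_*^{-3/2}\mathcal G\le\ep^{10},\qquad\ell_*^{-3/2}\mathcal G^2\le\omega .
\end{equation}
By (H1), $\|f\|_{L^\infty}\ls\ell_*^{-3/2}\|f\|_{2,*}$ and $\|f\|_{L^4}^2\ls\ell_*^{-3/2}\|f\|_{1,*}^2$. The inequalities of Lemma \ref{korn} hold uniformly in $\mathcal D$. By (H2) and (H3), the right side of \eqref{weak} is $O(\ep\|\xi\|_1+\omega)\|\varphi\|_1$. Choosing $\varphi$ with $\dv\varphi=q$, we find
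\begin{equation}\label{press}
\|q\|_0\ls\|D_tv\|_0+\|v\|_1+\|\xi\|_1+\omega .
\end{equation}

\emph{Step 1: energy evolution of the good unknown.} Put $z=v-\xi\cdot\nab U$, and $\theta=\xi\cdot n$ on $\Gamma$. By (H3), $\|z-v\|_1\ls\ep m\|\xi\|_1$. Expanding \eqref{constraint}, we get
\[
\dv z=-R_2-\xi\cdot\nab R_2+O(|\nab\xi||\nab v|+\ep|\nab\xi|^2).
\]
Since $\|\xi\|_{L^\infty}\ls\|\xi\|_1^{1/2}\|\xi\|_2^{1/2}\ls\ell_*^{-1/2}\mathcal G$, \eqref{boot} yields $\|\dv z\|_0\ls\omega$. From $D_tn=-(\nab U)^Tn+(n\cdot\nab U\,n)n$ we obtain
\[
D_t\theta=z\cdot n+(n\cdot\nab U\,n)\theta .
\]

Take $\varphi=z$ in \eqref{weak}. On the left side, replacing $J_\xi$, $\sC_\xi$ and $\sg_\xi$ by $1$, $I$ and $\sg$ costs $\|\nab\xi\|_{L^\infty}\mathcal G\|z\|_1\ls\omega\|z\|_1$. The remaining terms satisfy
\begin{align*}
\int_{\mathcal D}D_tv\cdot z&=\frac12\frac d{dt}\|z\|_0^2+O(\ep)(\|z\|_0+\|\xi\|_0)\|z\|_0,\\
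\int_{\mathcal D}\T(v,q):\nab z&\ge c\|z\|_1^2-C\ep^2m^2\|\xi\|_1^2-C\mathcal G\omega,\\
\int_\Gamma\xi_3\,n\cdot z&=\frac12\frac d{dt}|\theta|_0^2+O(\ep)\big(|\theta|_0^2+\|\xi\|_1\|z\|_1\big).
\end{align*}
In the last line we used $\xi_3=\theta+\xi\cdot(e_3-n)$, (H3), and the trace inequality from $H^1$ to $L^2\cap L^4$. We also have $\frac d{dt}\|\xi\|_1^2\ls\|\xi\|_1\|z\|_1+\ep m\|\xi\|_1^2$. Hence $\mathcal E=\|z\|_0^2+|\theta|_0^2+\ep m\|\xi\|_1^2$ satisfies
\[
\frac d{dt}\mathcal E+c\|z\|_1^2\le C\ep m\,\mathcal E+C\ep^{-10}\omega^2 .
\]
Take $C_0\ge C$. Since $T\le\ep^{-2}$, Gronwall's lemma gives $\mathcal E\ls\ep^{-12}\omega^2$. It follows that
\begin{equation}\label{step1}
\sup_{[0,t]}\|\xi\|_1^2+\int_0^t\big(\|\xi\|_1^2+\|v\|_1^2\big)\ls\ep^{-15}\omega(t)^2 .
\end{equation}

\emph{Step 2: energy evolution of the time derivative.} Put $\gamma=\|\nab v\|_{L^\infty}$. By \eqref{boot}, $\int_0^t\gamma^2\mathcal G^2\ls\omega(t)^2$. We differentiate \eqref{weak} in time with $D_t\varphi=0$, using $D_t\nab f=\nab D_tf-\nab f\,\nab U$, and then put $\varphi=D_tv$. This gives
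\begin{multline}\label{second}
\frac12\frac d{dt}\int_{\mathcal D}J_\xi|D_tv|^2+c\|D_tv\|_1^2-\int_{\mathcal D}J_\xi\,\mathsf g\,D_tq\\
\ls\big(\ep\|q\|_0+\|v\|_1+\|\xi\|_1+\gamma\mathcal G+\omega\big)\|D_tv\|_1 ,
\end{multline}
where $\mathsf g=\dv_\xi D_tv$. Differentiating \eqref{constraint} and $\dv U=R_2$, we find
\begin{equation}\label{gdef}
\mathsf g=\tr\big[(\nab_\xi(U+v))^2-(\nab U)^2\big]-(\dv_\xi-\dv)D_tU-D_tR_2 .
\end{equation}
Therefore
\begin{align*}
\|\mathsf g\|_0&\ls\ep(\|v\|_1+\|\xi\|_1)+\omega,\\
\|D_t\mathsf g\|_0&\ls\ep(\|D_tv\|_1+\|v\|_1+\|\xi\|_1)+\gamma(\|D_tv\|_1+\mathcal G)+\omega .
\end{align*}
We write $\int J_\xi\mathsf gD_tq=\frac d{dt}\int J_\xi\mathsf gq-\int J_\xi qD_t\mathsf g$ and integrate \eqref{second} in time. We bound $q$ by \eqref{press}, except in the product $\gamma\|q\|_0\|D_tv\|_1$, where we use $\|q\|_0\le\mathcal G$. We also use
\[
\|v(t)\|_1^2\ls\omega(0)^2+\int_0^t\big(\|v\|_1\|D_tv\|_1+\ep\|v\|_1^2\big).
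\]
By Cauchy's inequality, all terms containing $D_tv$ are absorbed on the left. With \eqref{step1} we arrive at
\begin{equation}\label{step2}
\sup_{[0,t]}\big(\|D_tv\|_0^2+\|v\|_1^2+\|q\|_0^2\big)+\int_0^t\big(\|D_tv\|_1^2+\|q\|_0^2\big)\ls\ep^{-15}\omega(t)^2 .
\end{equation}

\emph{Step 3: the highest derivatives.} We regard \eqref{constraint} and \eqref{weak} as a stationary Stokes system for $(v,q)$. We apply the local estimate of Lemma \ref{stokes} on balls of radius comparable to $\ell_*$ and sum. Products of $\nab\xi$ with $\nab v$ or $q$ are absorbed by \eqref{boot}. The terms $\mathsf G$ and $\ell_*\mathsf f$, and the term $(\dv_\xi-\dv)U$, contribute $O(\ep)\|\nab\xi\|_{k,*}$. For gravity we have $\|\xi_3\sC_\xi\|_{k,*}\ls\|\xi\|_0+\ep\|\nab\xi\|_{k,*}$, because $\ell_*+\|\xi\|_{L^\infty}\ls\ep$. Thus, for $k=1,2$,
\begin{equation}\label{ell}
\|\nab v\|_{k,*}+\|q\|_{k,*}\ls\ep\|\nab\xi\|_{k,*}+\mathfrak l_k,
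\end{equation}
where $\mathfrak l_k=\|D_tv\|_{k-1}+\|v\|_1+\|q\|_0+\|\xi\|_1+\omega$. Since $D_t\nab\xi=\nab v-\nab\xi\,\nab U$, (H2) and \eqref{ell} give
\[
\frac d{dt}\|\nab\xi\|_{2,*}\le C\ep\|\nab\xi\|_{2,*}+C\mathfrak l_2 .
\]
By \eqref{step1} and \eqref{step2}, $\int_0^{t'}\mathfrak l_2^2\ls\ep^{-15}\omega(t')^2$ for every $t'\le t$. Take $C_0\ge C$ and split Duhamel's integral into unit time intervals. This gives $\|\nab\xi\|_{2,*}\ls\ep^{-2}\ep^{-15/2}\omega$. Inserting this in \eqref{ell}, we obtain $\mathcal G^2\ls\ep^{-19}\omega^2$, which improves the assumption for small $\ep$.
\end{proof}

\section{Proof of main theorem}\label{secpf}

We first show that the initial velocity can be corrected so as to be exactly compatible. Put $k_0=2K+10$ and $k_1=k_0+2$.

\begin{lem}\label{compat}
Let $\bU^a$ be a smooth state. Suppose that
\[
\sum_{j\le k_1}\|\dt^j(\bU^a-(x,0,0))\|_{k_1}\qquad\text{and}\qquad\mathfrak e=\sum_{j\le K}\|\dt^j\N(\bU^a)\|_{Y^{k_0}}
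\]
are sufficiently small at $t=0$, depending only on $b$ and $K$. Then there is $u'$ with $\|u'\|_{k_0}\ls\mathfrak e$ such that the data determined by $\Phi^a(0)$ and $u^a(0)+u'$ are compatible to order $K$.
\end{lem}

\begin{proof}
Add to $\bU^a$ the perturbation $e^{\varkappa t}\sum_{j=0}^{K+1}(\vartheta\eta_je_3,u_j,p_j)t^j/j!$, where $\eta_0=u_{K+1}=p_{K+1}=0$. The unknowns are
\[
u_j\in H^{k_0-2j}\ \text{ with }u_j|_{\Sigma_b}=0,\qquad p_j\in H^{k_0-2j-1},\qquad\eta_{j+1}\in H^{k_0-2j-1},\qquad0\le j\le K.
\]
The derivatives $\dt^j(e^{-\varkappa t}\N)|_{t=0}$, $0\le j\le K$, define a smooth map from these unknowns to the spaces $H^{k_0-2j-2}\times H^{k_0-2j-1}\times H^{k_0-2j-3/2}\times H^{k_0-2j-1}$. At the rest state its linearization has the components
\[
\varkappa u_j+u_{j+1}-\dv\T(u_j,p_j),\quad\dv u_j,\quad\T(u_j,p_j)e_3+\eta_je_3,\quad\varkappa\eta_j+\eta_{j+1}-u_{j,3}.
\]

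We claim that this operator is invertible for a large fixed $\varkappa$. By Lemma \ref{korn} we may take the $u_j$ solenoidal. Divide the $j$th unknowns and equations by $\varkappa^j$. The last equations express $\eta_j$ through the data and through $\varkappa^{-1}u_{i,3}$, $i<j$. If the terms $\eta_je_3$ are dropped, the system for the $u_j$ is triangular. The Lax--Milgram lemma solves it from $j=K$ downward, with bounds uniform in $\varkappa$ for the norm $(\varkappa\|u\|_0^2+\|u\|_1^2)^{1/2}$ and its dual. The dropped terms have norm $O(\varkappa^{-1})$, so a Neumann series solves the full system. Repeated use of Lemma \ref{stokes} gives the stated regularity. This proves the claim, and the lemma follows from the inverse function theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\bU^a$ be given by Proposition \ref{approx}, and let $T$ be the time at which $\tau=\tau_*$.

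\emph{Step 1: the hypotheses of Section \ref{secap}.} We check (H1)--(H3) with a universal $C_*$, for $\ep$ small in terms of the other parameters. The long wave and the profile obey universal bounds, by Propositions \ref{bottom} and \ref{long} and by \eqref{profb}. For the moment let $N\ge10$. By Proposition \ref{approx} and the Sobolev inequality, the corrections $\bI$, $\bO$, $u^\sharp$ contribute $O(\ep^2)$ to $F$, $\nab u$ and $p$. The same is true for the derivatives $\hat\rho^k\nab^k\hat Z^j$ of these quantities.

The uncut map \eqref{prof} preserves $x_2$, is Lipschitz, and is uniformly bi-Lipschitz on each plane $x_2=\text{const}$. The gradient of $\Phi^a$ differs from its gradient by $o(1)$. Since $\ell_*\le\hat\rho$, this proves (H1).

In the fixed domain, $D_t=\dt+F^{-1}(u-\dt\Phi)\cdot\nab$. For $|x|\le3h$ this equals $sZ+F^{-1}(3sx_3e_3+\sv-sZ\Xi)\cdot\nab$. Hence, throughout $\Omega$,
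\begin{equation}\label{Dt}
D_t=s\hat Z+W\cdot\nab,\qquad\hat\rho^k|\nab^k\hat Z^jW|\la(\ep/h)\hat\rho .
\end{equation}
Let $\eta^{\rm out}$ be the height function of $\bO_b+\bO$, and let $\Xi^{\rm in}$ be the displacement of $\bI_0+\bI$. Define $H\circ\Phi^a=\eta^{\rm out}+\Xi_3^{\rm in}$. Then $H=y_3$ on $\Gamma$. The quantities $p_b-\eta_b$, $D\eta_b$ and $\Xi^{\rm in}$ are $O(\ep)$, so (H2) follows from \eqref{Dt}.

Since $\Xi^{\rm in}\in\I^{-1/2}(\Lambda^{1/2})$ and $\nab\Xi^{\rm in}$ is bounded, we have $\|\nab\Xi^{\rm in}\|_{L^3}+|\nab\Xi^{\rm in}|_0\la\Lambda^{1/2}\ell\le\ep^2$. This gives the first part of (H3). Finally,
\[
|\nab^2U|\circ\Phi^a\le C\big(\ep+\ep\sigma\ell\rho^{-2}+\ep^2\hat\rho^{-1}\big).
\]
By Lemma \ref{hardy}, the second part of (H3) holds with $m=1+\sigma\sqrt{\log\Lambda}$.

\emph{Step 2: choice of the parameters.} The constant $C_0$ of Proposition \ref{stab} is now universal. We set $N=2C_0+46$ and $K_1=2k_1+2$. By \eqref{res}, \eqref{Dt} and Lemma \ref{hardy}, $\mathfrak r\la h^{-1}\mu a$. Moreover $a\le12\ell_*^{3/2}$. For $\tau\ge\tau_1-1$ and small $\ep$,
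\[
\ep\int_t^Tm\le2\Big(1+\tfrac13\log(12/h)+4\sqrt{\log\Lambda}\Big)\le|\log\ep| .
\]
On this range, therefore, $\omega\ge\ep^{C_0+20}\ell_*^{3/2}$, while $\mathfrak r\la h^{-1}\ep^{C_0+22}\ell_*^{3/2}$. For $0\le\tau\le\tau_1-1$, the weight $\omega$ is bounded below by a power of $\ep$ that does not depend on $M'$. Taking $M'$ large, we obtain $\mathfrak r\le\omega$ on $[0,T]$.

\emph{Step 3: the data.} At $t=0$, each derivative in space or time of $\bI_0$, $\bI$, $\bO$ or $u^\sharp$ costs at most $C\ell_0^{-1}$, and these terms carry the factor $\sigma=\ell_0^{K_1}$. The long wave is $\la\ep^{0.1}$ in every Sobolev norm. So the first quantity in Lemma \ref{compat} tends to zero with $\ep$. The second is smaller than any prescribed power of $\ep$ if $M'$ is large.

Let $(u_0,\eta_0)$ be the data produced by that lemma. The initial surface is a graph, because $\Phi^a(0)$ is $H^{k_1}$-close to the identity. For small $\ep$ the norm of the data is at most $\delta$.

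Consider a regular solution with these data. At $t=0$ we have $\xi=0$ and $\|v\|_2\ls\mathfrak e$. Also $D_tv=0$ on $\Sigma_b$, $\dv D_tv$ is given by \eqref{gdef}, and
\[
D_tv+\nab q=\dv\sg v-R_1\ \text{ in }\mathcal D,\qquad q=n\cdot(\sg v\,n+R_3)\ \text{ on }\Gamma .
\]
Subtract from $q$ an $H^1$ extension of its boundary value, and test with the gradient of the remainder. This gives
\[
\|D_tv\|_0+\|q\|_1\ls\|v\|_2+\|R_1\|_0+|R_3|_1+\|D_tR_2\|_0\ls\mathfrak e .
\]
So the initial hypothesis of Proposition \ref{stab} holds for large $M'$.

\emph{Step 4: conclusion.} We have \eqref{close} on every interval of existence $[0,T']\subset[0,T]$. The surface of the solution is the image of $\Gamma$ under $y\mapsto y+\xi$. Its height is therefore $\la\ep^{0.99}$. Also $\int_0^{T'}\|\nab u\|_{L^\infty}\ls\ep T+\ep^{10}T^{1/2}$. This proves (1).

At time $T$ we have $\lambda=3$ near $x_2'=0$. By \eqref{over}, the outer normal to $\Gamma$ at the image of $x'=(\sqrt3,0,0)$ has vertical component
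\[
\frac{\operatorname{Re}f'(\sqrt3)}{|f'(\sqrt3)|}+o(1)=-\frac1{2\sqrt7}+o(1).
\]
By \eqref{close}, the same holds at the corresponding point of the surface of the solution. This proves (2). The outer normal to a graph has positive vertical component, and the last assertion follows.
\end{proof}

\appendix
\section{Analytic tools}

\subsection{Korn and divergence inequalities}

\begin{lem}\label{korn}
Let $\mathcal D$ be the image of $\Omega$ under a map that fixes $\Sigma_b$ and is bi-Lipschitz. For fields $\varphi$ vanishing on $\Sigma_b$ we have $\|\varphi\|_1\ls\|\sg\varphi\|_0$. Every $q\in L^2$ is the divergence of such a field with $\|\varphi\|_1\ls\|q\|_0$. The constants depend only on $b$ and on the bi-Lipschitz constant.
\end{lem}

\begin{proof}
Cut $\Omega$ into columns over unit squares. Their images are John domains with uniform constants. On a John domain, every $L^2$ function of mean zero is the divergence of an $H^1_0$ field, with a uniform bound \cite{ADM}. By duality this gives $\|\nab\varphi-\mathsf A\|_0\ls\|\sg\varphi\|_0$ on each column, for some constant skew matrix $\mathsf A$. The condition on the bottom controls $\mathsf A$ and $\varphi$. For the second claim, we remove the mean of $q$ on each column by a field with nonzero flux through the top of that column.
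\end{proof}

\subsection{Stokes elliptic estimates}
We use the traction problem
\begin{equation}\label{traction}
-\dv\T(u,p)=R_1,\quad\dv u=R_2,\qquad\T(u,p)e_3=R_3\text{ on }\Sigma,\qquad u=0\text{ on }\Sigma_b,
\end{equation}
and the rigid-lid problem
\begin{equation}\label{lid}
-\Delta V+\nab P=\mathsf F,\quad\dv V=0,\qquad V_3=\p_3V_h=0\text{ on }\Sigma,\qquad V=0\text{ on }\Sigma_b .
\end{equation}

\begin{lem}\label{stokes}
\emph{(1)} Consider the Stokes system in a unit ball, possibly meeting a smooth boundary with one of the above conditions. On the ball of half the radius, $\|\nab u\|_{k+1}+\|p\|_{k+1}$ is bounded by a constant times
\[
\|\nab u\|_0+\|p\|_0+\|R_1\|_k+\|R_2\|_{k+1}+|R_3|_{k+1/2}
\]
on the full ball. With a traction condition the term $\|p\|_0$ may be omitted. In the other cases it may be omitted after a constant is subtracted from $p$.

\emph{(2)} Problems \eqref{traction} and \eqref{lid} are uniquely solvable in $\Omega$, the second up to a constant in $P$, with
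\[
\|u\|_{k+2}+\|p\|_{k+1}\ls\|R_1\|_k+\|R_2\|_{k+1}+|R_3|_{k+1/2},\qquad\|V\|_{k+2}+\|\nab P\|_k\ls\|\mathsf F\|_k .
\]
The constants depend only on $\inf b$ and on bounds for $b$ and finitely many of its derivatives.
\end{lem}

\begin{proof}
Part (1) is the estimate of Agmon, Douglis and Nirenberg \cite{ADN}, together with the local pressure bound obtained from the weak formulation; see also \cite{B1}. For (2), Lemma \ref{korn} and the Lax--Milgram lemma give weak solutions, and we sum (1) over a cover by balls.
\end{proof}

In the half-space $x_3<0$, let $\bar k$ and $\phi$ be harmonic. Direct computation shows that the following are Stokes flows, with the stated values on $\Sigma$:
\begin{equation}\label{half}
\begin{aligned}
u&=x_3\nab\bar k-\bar ke_3,&p&=2\p_3\bar k:&\T e_3&=-2|D|\bar k\,e_3,&u_3&=-\bar k;\\
u&=(D\phi,0)+x_3\nab\p_3\phi,&p&=2\p_3^2\phi:&\T e_3&=(2D|D|\phi,0),&u_3&=0 .
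\end{aligned}
\end{equation}
So the traction $-we_3$ produces $u_3=-\frac12|D|^{-1}w$ on $\Sigma$, and a horizontal gradient traction produces $u_3=0$.

\subsection{Hardy inequalities}

\begin{lem}\label{hardy}
For $f\in\dot H^1\cap L^6$ on the lower half-space,
\[
\|f/\rho\|_0+|\rho^{-1/2}f|_0\le C\log\Lambda\,\|\nab f\|_0,\qquad\|\ell\rho^{-2}f\|_0\le C\sqrt{\log\Lambda}\,\|\nab f\|_0,
\]
with an absolute constant $C$. Consequently $\|f/\hat\rho\|_0+|\hat\rho^{-1/2}f|_0\la h^{-1}\|f\|_1$ on $\Omega$.
\end{lem}

\begin{proof}
By scaling, take $\ell=1$. Put $r=|(x_1,x_3)|$. Outside the cylinder $\{r\le4\Lambda,\ |x_2|\le4\Lambda\}$ we have $\rho\sim|x|$, and the classical Hardy inequality applies. Inside it, $\rho\ge1+r$. On each cross-section $S$, radial integration bounds the mean of $f^2$ over the half-circle of radius $r$ by
\[
C\log(8\Lambda/r)\int_S|\nab f|^2+C\Lambda^{-2}\int_Sf^2 .
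\]
We integrate this against $(1+r)^{-2}r\,dr\,dx_2$ or $(1+r)^{-4}r\,dr\,dx_2$, and we bound $\Lambda^{-2}\int f^2$ by the classical Hardy inequality. For the trace, integrate $\p_3(f^2/\rho)$ in $x_3$.
\end{proof}

\subsection{A multiplier estimate}

\begin{lem}\label{mult}
Let $\rho>0$ be $1$-Lipschitz on $\R^2$, and let $\mathcal T=\exp(-\gamma|D|^{-1})$ with $\gamma\ge0$. Then
\[
|\rho^kD^k\mathcal Tf|_0\le C_k\sum_{j\le k}|\rho^jD^jf|_0,
\]
with $C_k$ independent of $\rho$ and $\gamma$.
\end{lem}

\begin{proof}
The case $k=0$ is Plancherel's theorem. The symbol satisfies Mikhlin's bounds uniformly in $\gamma$. So away from the origin, the $k$th derivatives of the kernel are $O(|x|^{-2-k})$. Cover $\R^2$ by discs of radius comparable to $\rho$, whose fourfold dilates have bounded overlap. For each disc, split $f$ by a cutoff that equals $1$ on the double disc. For the near part we use the $L^2$ bound. For $k\ge1$, the contribution of the far part is pointwise at most $C\rho^{-k}$ times the Hardy--Littlewood maximal function of $f$. Summing over the discs proves the lemma.
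\end{proof}

\end{document}
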